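# Higher transfer maps on local cohomology, and the three copies conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Goel, Jeffries and Singh described the top local cohomology of a modular invariant ring when the group has no transvections. We extend their theorem to the lower local cohomology modules and find the exact point at which the description fails. We then prove a nonvanishing theorem for these modules. It gives a sharp upper bound on depth that is independent of the group order. As a consequence we prove Kemper's three copies conjecture: the invariants of three or more copies of a faithful modular representation are never Cohen–Macaulay.

## 1. Results

Let $K$ be a field of characteristic $p>0$, let $V$ be a $K$-vector space of dimension $n$, and let $G\le \mathrm{GL}(V)$ be a finite group of order divisible by $p$. Put $R=\mathrm{Sym}(V^*)$ and $S=R^G$, and let $\mathfrak n$ be the homogeneous maximal ideal of $S$. Set

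$$E=H^n_{\mathfrak n}(R),\qquad \mathfrak t=\mathrm{Tr}(R)\subseteq S,\qquad c=\min\{\operatorname{codim}V^g : g\in G \text{ has order } p\},$$

where $\mathrm{Tr}=\sum_{g\in G}g$. The group $G$ has no transvections exactly when $c\ge2$.

### What was known

Goel, Jeffries and Singh [GJS, Theorem 3.1] proved that if $c\ge 2$, the transfer induces an isomorphism $H_0(G,E)\cong H^n_{\mathfrak n}(S)$. Broer [B] described the dual of $H^n_{\mathfrak n}(S)$ for arbitrary $G$ using the different, and Maithani [M] made this explicit for permutation groups. These results concern only the top module. Puthenpurakal [P] recently studied the annihilators of the lower modules.

Ellingsrud and Skjelbred [ES] proved that, for a Sylow $p$-subgroup $G_p$,

$$\operatorname{depth}S\ \ge\ \min\{n,\ \dim V^{G_p}+2\}, \tag{1}$$

with equality for cyclic $p$-groups. In the other direction, work of Kemper [K1] and Lorenz–Pathak [LP, §5] shows that if $S$ is Cohen–Macaulay, then $c\le r+1$, where $r$ is the least positive degree with $H^r(G,R)\ne0$. When $p^2\nmid |G|$, this gives $c\le 2p-2$ [LP, §5].

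Kemper [K2, Vermutung 3.12] conjectured that $S$ is never Cohen–Macaulay if $V$ is a sum of $m\ge3$ copies of a faithful module. This was known for $p$-groups [CGHSW], and for general $G$ when $m$ is sufficiently large in terms of $G$ [K1]. Lorenz [L] proved the multiplicative analogue and recorded the original conjecture as open. I know of no subsequent solution.

### What is new

**Theorem A.** *There are degree-preserving $S$-linear maps*

$$\tau_i\colon H_i(G,E)\longrightarrow H^{n-i}_{\mathfrak n}(S)\qquad(i\ge0),$$

*with $\tau_0$ induced by the transfer, that have the following properties.*

1. *The map $\tau_i$ is an isomorphism for $0\le i\le c-2$.*
2. *The map $\tau_{c-1}$ is surjective and is never injective. Its kernel is isomorphic to the cokernel of $H^{n-c}_{\mathfrak n}(S)\to H^{n-c}_{\mathfrak n}(S/\mathfrak t)$. The graded dual of this kernel has Krull dimension exactly $n-c$.*

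The case $i=0$ of part 1 is the main theorem of [GJS]. Part 2 with $c=1$ shows that its conclusion fails for *every* group containing a transvection. Theorem 2.1 below is a more general version, which computes both $H^n_{\mathfrak n}(S)$ and $H^{n-1}_{\mathfrak n}(S)$ for all $G$.

Theorem A has a short proof. Most of the paper is devoted to showing that the lower modules do not all vanish.

**Theorem B.** *Let $g\in G$ have order $p$, and suppose that $V^g$ is maximal under inclusion among the fixed spaces of elements of order $p$. Let $k+1$ be the size of the largest Jordan block of $g$. Then*

$$\operatorname{depth}S\ \le\ \dim V^g+\min\{2k+1,\ 2p-2\},$$

*and $\operatorname{depth}S\le\dim V^g+2$ if $k=1$. In particular,*

$$\operatorname{depth}S\ \le\ n-c+2p-2. \tag{2}$$

*If $c\ge 2p-1$, then $H^{n-i}_{\mathfrak n}(S)\cong H_i(G,E)$ is nonzero for some $i$ with $c-2p+2\le i\le c-2$.*

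So if $S$ is Cohen–Macaulay, then $G$ contains an element of order $p$ with $\operatorname{rank}(g-1)\le 2p-2$, whatever its Sylow subgroup is.

**Theorem C.** *If $V=W_1\oplus\dots\oplus W_m$, where each $W_j$ is a faithful $KG$-module, then*

$$\dim S-\operatorname{depth}S\ \ge\ m-2 .$$

*In particular, the three copies conjecture is true.*

The $W_j$ need not be isomorphic. Both (2) and Theorem C are sharp for every $p$; see §6.

All statements are compatible with extension of the ground field, so **we assume from now on that $K$ is algebraically closed.** We fix a graded Noether normalization $A\subseteq S$.

## 2. The higher transfer maps

Let $X$ be a nonempty finite $G$-set. For $j\ge-1$ put

$$C_j=(K[X^{j+1}]\otimes_K R)^G\ \cong\bigoplus_{\sigma\in X^{j+1}/G}R^{G_\sigma},$$

where $K[Y]$ denotes the vector space with basis $Y$. Thus $C_{-1}=S$. The differential $\delta$, the usual alternating sum of the maps omitting one coordinate, makes $C_\bullet$ a complex of finitely generated graded $S$-modules. Define

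$$\mathfrak t_X=\delta(C_0)=\sum_{x\in X}\mathrm{Tr}_{G_x}^G(R^{G_x}),$$

$$c_X=\min\{\operatorname{codim}V^Q: Q\le G \text{ is a $p$-subgroup with } X^Q=\emptyset\},$$

with $\min\emptyset=\infty$. Let $\mathcal E_X$ be the complex with terms $H^n_{\mathfrak n}(C_j)$ for $j\ge0$.

**Theorem 2.1.** *Suppose that $R^{G_\sigma}$ is Cohen–Macaulay for every nonempty tuple $\sigma$ of elements of $X$. Then there are natural graded maps*

$$\tau_i\colon H_i(\mathcal E_X)\to H^{n-i}_{\mathfrak n}(S),$$

*and these are isomorphisms for $i\le c_X-2$. If $c_X<\infty$ and $d=n-c_X$, there is an exact sequence*

$$H^d_{\mathfrak n}(S)\to H^d_{\mathfrak n}(S/\mathfrak t_X)\to H_{c_X-1}(\mathcal E_X)\xrightarrow{\ \tau_{c_X-1}\ }H^{d+1}_{\mathfrak n}(S)\to0,$$

*and the graded dual of $\ker\tau_{c_X-1}$ is nonzero, of dimension $d$.*

*Proof.* **Step 1: the zero set of $\mathfrak t_X$.** This step is known; see [LP, §1]. Let $v\in V$ and $z=\sum_x x\otimes f_x\in C_0$. The function $x\mapsto f_x(v)$ is constant on $G_v$-orbits. Hence $\delta z=\sum f_x$ vanishes at $v$ if all these orbits have size divisible by $p$.

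Conversely, let $x\in X$. Since invariants of a finite group separate orbits, there is $f\in R^{G_x}$ equal to $1$ on $G_xv$ and to $0$ on the rest of $Gv$. Then $\mathrm{Tr}_{G_x}^G(f)(v)=|G_vx|$.

Thus $v$ is a zero of $\mathfrak t_X$ exactly when all $G_v$-orbits on $X$ have size divisible by $p$. Equivalently, a Sylow $p$-subgroup of $G_v$ has no fixed point in $X$. The zero set of $\mathfrak t_X$ in $V$ is therefore

$$\bigcup\{V^Q : Q \text{ a $p$-subgroup with } X^Q=\emptyset\}. \tag{3}$$

In particular, $\dim S/\mathfrak t_X=d$ if $c_X<\infty$, and $\mathfrak t_X=S$ otherwise.

**Step 2: $\mathfrak t_X$ annihilates the homology of $C_\bullet$.** For $z$ as above, the formula

$$h(\sigma\otimes f)=\sum_x (x,\sigma)\otimes f_xf$$

is $G$-equivariant. It defines maps $C_j\to C_{j+1}$ for which $\delta h+h\delta$ is multiplication by $\delta z$.

**Step 3: hypercohomology.** Let $L$ be the cochain complex with $L^{-j}=C_j$ for $j\ge0$, and let $Z$ be the cone of $L\to S$. The cohomology of $Z$ lies in degrees $\le0$ and is annihilated by $\mathfrak t_X$. Moreover $H^0(Z)=S/\mathfrak t_X$.

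Write $\mathbb H^*$ for cohomology after tensoring with the Čech complex on a homogeneous system of parameters of $S$. The Čech complex is bounded, so both hypercohomology spectral sequences converge.

Each term of $L$ is a maximal Cohen–Macaulay module. Hence $\mathbb H^{n-i}(L)=H_i(\mathcal E_X)$, and $L\to S$ induces $\tau_i$. If $c_X=\infty$, then $Z$ is acyclic and we are done. Otherwise, the terms of

$$H^a_{\mathfrak n}(H^b(Z))\Longrightarrow\mathbb H^{a+b}(Z)$$

vanish unless $a\le d$ and $b\le0$. So $\mathbb H^j(Z)=0$ for $j>d$, and $\mathbb H^d(Z)=H^d_{\mathfrak n}(S/\mathfrak t_X)$. The isomorphisms and the exact sequence now follow from

$$\cdots\to\mathbb H^{j-1}(Z)\to\mathbb H^j(L)\to H^j_{\mathfrak n}(S)\to\mathbb H^j(Z)\to\cdots.$$

**Step 4: the kernel.** By local duality, the dual of $\ker\tau_{c_X-1}$ is, up to a shift, the kernel of

$$\operatorname{Ext}^{c_X}_A(S/\mathfrak t_X,A)\longrightarrow\operatorname{Ext}^{c_X}_A(S,A).$$

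The source is nonzero of dimension $d$, because $S/\mathfrak t_X$ has codimension $c_X\ge1$. Since $S$ is torsion-free over $A$, the Auslander–Buchsbaum formula shows that the target vanishes at every prime of height $c_X$. So the kernel is nonzero of dimension $d$. ∎

*Proof of Theorem A.* Take $X=G$ with the left translation action. Then all $G_\sigma$ are trivial, $\mathfrak t_X=\mathfrak t$, and $c_X=c$. The complex $K[G^{\bullet+1}]$ is a free resolution of the trivial module. The norm map identifies $(K[G^{\bullet+1}]\otimes R)_G$ with $L$, and it identifies $L^0\to S$ with $\mathrm{Tr}$. Therefore $H_i(\mathcal E_X)=H_i(G,E)$, and Theorem 2.1 applies. ∎

We note three consequences.

* **All groups.** Take $X=\coprod G/Q$, where $Q$ runs over the $p$-subgroups with $\operatorname{codim}V^Q\le2$. The hypothesis of Theorem 2.1 holds by (1), and $c_X\ge3$. So $H^n_{\mathfrak n}(S)\cong H_0(\mathcal E_X)$ and $H^{n-1}_{\mathfrak n}(S)\cong H_1(\mathcal E_X)$, even when $G$ contains transvections.
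* **Degree $-n$.** Since $E_{-n}\cong\bigwedge^nV$, we have $[H^{n-i}_{\mathfrak n}(S)]_{-n}\cong H_i(G,\bigwedge^nV)$ for $i\le c-2$.
* **A complete description.** If $\operatorname{codim}V^{G_p}=c\ge2$, then Theorem A and (1) determine every $H^j_{\mathfrak n}(S)$. This applies to all groups without transvections for which $p^2\nmid|G|$.

## 3. Reduction to a stabilizer

For §§3–5, fix $g$ and $k$ as in Theorem B, so that $1\le k\le p-1$. Put

$$F=V^g,\qquad \gamma=\operatorname{codim}F,\qquad \Gamma=\{h\in G: h \text{ fixes } F\text{ pointwise}\},$$

$$\rho=\inf\{r\ge1: H^r(\Gamma,R)\ne0\}.$$

The following lemma combines Kemper's method of passing to pointwise stabilizers [K4] with the spectral sequences of [ES].

**Lemma 3.1.** *If $\rho<\gamma$, then $H_{\mathfrak n}^{\dim F+\rho+1}(S)\ne0$. In all cases, $\operatorname{depth}S\le\dim F+\rho+1$.*

*Proof.* The inequality is trivial if $\rho\ge\gamma$, so assume $\rho<\gamma$. Let $\mathfrak p\subset S$ be the prime of invariants vanishing on $F$. It has height $\gamma$. By (3) and the maximality of $F$, it is a minimal prime of $\mathfrak t$. The ideal $\mathfrak t$ annihilates $H^b(G,R)$ for $b>0$, by the projection formula for corestriction [LP, Lemma 1.3]. So $H^b(G,R)_{\mathfrak p}$ has finite length for $b>0$.

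We claim that $H^\rho(G,R)_{\mathfrak p}\ne0$. The points $v\in F$ with $G_v=\Gamma$ form a dense open subset of $F$. For such a point, let $\widehat S$ be the completion of $S$ at the image of $v$. Then $R\otimes_S\widehat S=\prod_{w\in Gv}\widehat R_w$. Translation by $v$ commutes with $\Gamma$, so $\widehat R_v\cong\prod_jR_j$ as $\Gamma$-modules. Flatness and Shapiro's lemma give

$$H^\rho(G,R)\otimes_S\widehat S\cong H^\rho(\Gamma,\widehat R_v)\cong\prod_jH^\rho(\Gamma,R_j)\ne0.$$

The support of the finitely generated module $H^\rho(G,R)$ is closed, so it contains $\mathfrak p$. This proves the claim.

The two spectral sequences with second pages

$$H^a_{\mathfrak p}\big(H^b(G,R_{\mathfrak p})\big)\qquad\text{and}\qquad H^a\big(G,H^b_{\mathfrak p}(R_{\mathfrak p})\big)$$

have the same abutment; see [ES] or [LP, §2]. Since $R_{\mathfrak p}$ has depth $\gamma$, the second shows that the abutment vanishes in degrees below $\gamma$. In the first, only terms with $a=0$ or $b=0$ can be nonzero, and the term at $(0,\rho)$ is nonzero. It must therefore map nontrivially to position $(\rho+1,0)$. Hence $H^{\rho+1}_{\mathfrak p}(S_{\mathfrak p})\ne0$.

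Local duality over $A_{\mathfrak p\cap A}$ now gives $\operatorname{Ext}_A^{\gamma-\rho-1}(S,A)\ne0$. Graded local duality then gives $H_{\mathfrak n}^{n-\gamma+\rho+1}(S)\ne0$. ∎

## 4. The structure of the stabilizer

By the maximality of $F$,

$$V^u=F\quad\text{for every nonidentity $p$-element } u\in\Gamma. \tag{4}$$

This condition is very restrictive. Lorenz [L] used minimal isotropy groups in a similar spirit for lattices.

Let $P$ be a Sylow $p$-subgroup of $\Gamma$ containing $g$, and let $J$ be the augmentation ideal of $KP$. Put $V_j=\{v\in V:J^{j+1}v=0\}$, so that $V_{-1}=0$ and $V_0=F$. By Schur–Zassenhaus, write $N_\Gamma(P)=P\rtimes T$, where $p\nmid|T|$.

**Lemma 4.1.**

1. *The group $P$ is elementary abelian.*
2. *For every $K\Gamma$-module $U$ and every $r\ge1$, restriction gives $H^r(\Gamma,U)\cong H^r(P,U)^T$.*
3. *The group $P$ is a vector space over a finite field $\mathbb F_q$, and $T$ acts on it by scalars through an injective homomorphism $\chi\colon T\to\mathbb F_q^\times$. The set $\chi(T)$ spans $\mathbb F_q$ over $\mathbb F_p$.*
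4. *We have $V_j=\ker(g-1)^{j+1}$ for all $j\ge0$.*

*Proof.* (1) A $p$-group has a nonzero fixed vector on $V/F$, so $V_1\ne F$. The map

$$\lambda\colon P\to\operatorname{Hom}_K(V_1/F,F),\qquad u\mapsto u-1,$$

is a homomorphism to an additive group. By (4), the linear map $\lambda(u)$ is injective for every $u\ne1$. In particular $\lambda$ is injective, so $P$ is elementary abelian.

(2) Let $1\ne u\in P$, and let $h\in\Gamma$ be an element of order prime to $p$ that commutes with $u$. Then $(h-1)V$ is a $u$-stable complement to $V^h$. Since $V^h\supseteq F=V^u$, this complement has no nonzero $u$-fixed vector. It is therefore zero, and $h=1$.

Thus $C_\Gamma(u)$ is a $p$-group containing $P$, so it equals $P$. Since the Sylow $p$-subgroups of $\Gamma$ are abelian, distinct ones intersect trivially. The assertion follows from the Cartan–Eilenberg stable element theorem.

(3) For $h\in T$ we have $\lambda(huh^{-1})=\lambda(u)\circ h^{-1}$, because $h$ is trivial on $F$. Let $B\subseteq\operatorname{End}_K(V_1/F)$ be the $\mathbb F_p$-span of the image of $T$. This is a finite ring, and $\lambda(P)$ is a right $B$-module.

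If $0\ne b\in B$, then $\lambda(g)b\ne0$, since $\lambda(g)$ is injective. As a nonzero element of $\lambda(P)$, the map $\lambda(g)b$ is injective. Hence $b$ is injective. So $B$ is a finite ring without zero divisors, and by Wedderburn's theorem it is a field $\mathbb F_q$.

Let $\chi(h)\in B$ be the image of $h^{-1}$. The kernel of $\chi$ centralizes $g$, so it is trivial by the proof of part 2.

(4) The case $j=0$ is clear. If $j\ge1$ and $(g-1)^{j+1}v=0$, then $(g-1)^jv\in F$. Since $KP$ is commutative, $(g-1)^jJv=0$. By induction $Jv\subseteq V_{j-1}$, so $v\in V_j$. The reverse inclusion is clear. ∎

### Weights and cohomology classes

Write $q=p^e$ and fix an embedding $\mathbb F_q\subset K$. The group $T$ is cyclic of order prime to $p$, so it acts diagonalizably on every $KT$-module. We call the character of a $T$-eigenvector its *weight*. The characters

$$\chi_i=\chi^{p^i}\qquad(i\in\mathbb Z/e)$$

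are distinct, because $\chi(T)$ spans $\mathbb F_q$. They are the weights of $J/J^2\cong K\otimes_{\mathbb F_p}P$. For $j\ge1$, let $\Sigma_j$ be the set of products of $j$ of the $\chi_i$, with repetitions allowed.

Choose an $\mathbb F_q$-linear map $\alpha\colon P\to\mathbb F_q$ with $\alpha(g)=1$. Define

$$a_i=\alpha^{p^i}\in\operatorname{Hom}(P,K)=H^1(P,K),\qquad b_i=\beta(a_i)\in H^2(P,K),$$

where $\beta$ is the $K$-linear extension of the Bockstein. Both classes have weight $\chi_i^{-1}$. They restrict to the standard generators of $H^1(\langle g\rangle,K)$ and $H^2(\langle g\rangle,K)$.

Finally, put $M=V^*=R_1$, and let $N\subset M$ be the annihilator of $F$. Then $N=JM=(g-1)M$, and $M/N=F^*$ is a trivial $\Gamma$-module.

## 5. Cohomology classes of low degree

**Lemma 5.1.**

1. *If $1\in\Sigma_j$, then $\rho\le2j-1$.*
2. *If $N^P$ contains a nonzero vector $x$ whose weight lies in $\Sigma_j$, then $\rho\le2j$.*

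*Proof.* (1) Suppose $\chi_{i_1}\cdots\chi_{i_j}=1$. Then $a_{i_1}b_{i_2}\cdots b_{i_j}$ is $T$-invariant and has nonzero restriction to $\langle g\rangle$. By Lemma 4.1(2), $H^{2j-1}(\Gamma,R_0)\ne0$.

(2) Let $x$ have weight $\chi_{i_1}\cdots\chi_{i_j}$. The class $b_{i_1}\cdots b_{i_j}\,x\in H^{2j}(P,N)$ is $T$-invariant. Since $(g-1)^{p-1}N=(g-1)^pM=0$, we have $H^{2j}(\langle g\rangle,N)=N^g$, and our class restricts to $x\neq0$. Hence $H^{2j}(\Gamma,N)\ne0$. The exact sequence

$$H^{2j-1}(\Gamma,F^*)\to H^{2j}(\Gamma,N)\to H^{2j}(\Gamma,M)$$

shows that $H^{2j-1}(\Gamma,R_0)\neq0$ or $H^{2j}(\Gamma,R_1)\neq0$. ∎

**Proposition 5.2.** *Let $W$ be a $K\Gamma$-direct summand of $V$ on which the largest Jordan block of $g$ has size $j+1\ge2$. Then $\rho\le2j$. In particular, $\rho\le2k$.*

*Proof.* By Lemma 4.1(4), $J^{j+1}W^*=0$. So $0\ne J^jW^*\subseteq N^P$. As a $T$-module, $J^jW^*$ is a quotient of $(J/J^2)^{\otimes j}\otimes(W^*/JW^*)$. The group $T$ acts trivially on $W^*/JW^*=(W^P)^*$, because $W^P\subseteq F$. So all weights of $J^jW^*$ lie in $\Sigma_j$, and Lemma 5.1(2) applies. ∎

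We now improve this bound by one in the two extreme cases, $k=1$ and $k=p-1$.

**Proposition 5.3.** *If $k=1$ and $\gamma\ge3$, then $\rho=1$.*

*Proof.* If $q=2$, then $T=1$ and Lemma 5.1(1) applies. Assume $q>2$, and suppose for a contradiction that $H^1(P,R)^T=0$.

**Step 1: a cocycle.** Since $J^2M=0$, the group $P$ acts trivially on $N$. By the preceding proof, the weights of $N$ are among the $\chi_i$. Also $\dim N=\gamma\ge3$.

Among any three elements of $\mathbb Z/e$, two are at cyclic distance at most $e/3$. Twisting the embedding $\mathbb F_q\subset K$ by a power of Frobenius if necessary, we obtain linearly independent $x_1,x_2\in N$ of weights $\chi_0,\chi_s$, with $0\le s\le e/3$. Put $\ell=p^s$. Then

$$2\ell<q. \tag{5}$$

For odd $p$ this holds because $s<e$. For $p=2$ we have $e\ge2$, and so $s\le e-2$.

The classes $a_0x_1$ and $a_sx_2$ in $H^1(P,M)$ are $T$-invariant, so they vanish. Thus there are $y_1,y_2\in M$ with

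$$uy_1=y_1+\alpha(u)x_1,\qquad uy_2=y_2+\alpha(u)^\ell x_2\qquad(u\in P).$$

Averaging over $T$, we may take $y_1$ and $y_2$ to be $T$-invariant. Then

$$w=x_1^\ell y_2-y_1^\ell x_2$$

is $P$-invariant of weight $\chi_s$. So $a_sw\in H^1(P,R)$ is $T$-invariant and vanishes as well. Choose $z\in R$ with

$$uz-z=\alpha(u)^\ell w\qquad(u\in P). \tag{6}$$

**Step 2: restriction to four variables.** For $\mu\in\mathbb F_q$, write $g^\mu$ for the scalar multiple of $g$ by $\mu$ in $P$. Let $P'=\{g^\mu:\mu\in\mathbb F_q\}$. Choose weight vectors $v_1,v_2\in V$ with $x_i(v_j)=\delta_{ij}$.

The map $\mu\mapsto(g^\mu-1)v_j\in F$ is additive. For $h\in T$ we have

$$(g^{\chi(h)}-1)v_j=(g-1)h^{-1}v_j\in K(g-1)v_j.$$

Since $\chi(T)$ spans $\mathbb F_q$, the space

$$V'=\langle v_1,\ v_2,\ (g-1)v_1,\ (g-1)v_2\rangle$$

is $P'$-stable. We have $x_i((g-1)v_j)=0$ and $y_i((g-1)v_j)=-\delta_{ij}$. Hence $x_1,x_2,y_1,y_2$ restrict to a basis of $V'^*$. Restricting (6) to $V'$ gives a polynomial $\bar z$ such that, for all $\mu\in\mathbb F_q$,

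$$\bar z(x_1,x_2,\,y_1+\mu x_1,\,y_2+\mu^\ell x_2)-\bar z(x_1,x_2,y_1,y_2)=\mu^\ell(x_1^\ell y_2-y_1^\ell x_2). \tag{7}$$

**Step 3: comparison of coefficients.** The substitution preserves the degree in $(x_1,y_1)$ and the degree in $(x_2,y_2)$. So we may assume that $\bar z$ has bidegree $(\ell,1)$. Both sides of (7) then have degree at most $2\ell$ in $\mu$. By (5), equation (7) is an identity of polynomials in $\mu$.

Let $\kappa$ be the coefficient of $y_1^\ell y_2$ in $\bar z$. Comparing coefficients of $\mu^{2\ell}x_1^\ell x_2$ in (7) gives $\kappa=0$. Comparing coefficients of $\mu^\ell y_1^\ell x_2$ gives $\kappa=-1$. This is a contradiction. ∎

The next proof detects a class on a cyclic shifted subgroup, a device from Carlson's theory of rank varieties [C].

**Proposition 5.4.** *If $p$ is odd, then $\rho\le2p-3$.*

*Proof.* Suppose that $\rho>2p-3$. By Proposition 5.2, $k=p-1$. Choose a nonzero weight vector $x\in J^kM\subseteq N^P$, of weight $\psi$ say. Choose $v\in V$ of weight $\psi^{-1}$ with $x(v)=1$. Then $v\notin V_{k-1}$. By Lemma 5.1,

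$$1\notin\Sigma_{p-1},\qquad\text{and}\qquad\psi\notin\Sigma_j\ \text{ for }1\le j<k. \tag{8}$$

**Step 1: operators.** Decompose the class of $g-1$ in $J/J^2$ into components of weights $\chi_i$. The involution $\iota\colon u\mapsto u^{-1}$ of $KP$ commutes with $T$ and acts as $-1$ on $J/J^2$. The group $T\times\langle\iota\rangle$ has order prime to $p$. So the components lift to elements $\partial_i\in J$ of weight $\chi_i$ with $\iota(\partial_i)=-\partial_i$.

Put $D=\sum_i\partial_i$, so that $D\equiv g-1 \pmod{J^2}$. By Lemma 4.1(4),

$$D^jw=(g-1)^jw\in F\setminus\{0\}\qquad\text{for } w\in V_j\setminus V_{j-1}. \tag{9}$$

View $a_i$ as a linear form on $J/J^2$. Its weight and the equality $a_i(g)=1$ give $a_i(\partial_j)=\delta_{ij}$.

**Step 2: $\partial_i\partial_jV_2=0$ for $i\ne j$.** Suppose that $w\in V_2$ is a weight vector with $z=\partial_i\partial_jw\ne0$. As $l$ varies, the vectors $\partial_l\partial_jw$ lie in distinct weight spaces. They also lie in $F$, where $T$ acts trivially. So they vanish for $l\ne i$. Likewise $\partial_l\partial_iw=0$ for $l\ne j$.

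Hence $D\partial_jw=z=D\partial_iw$. By (9), the vector $\partial_jw-\partial_iw\in V_1$ lies in $F$. Applying $\partial_i$ gives $z=\partial_i^2w=0$, a contradiction.

**Step 3: if $\partial_iv\ne0$, then $\psi=\chi_i^{p-1}$.** Let $\partial_iv\in V_j\setminus V_{j-1}$, where $0\le j\le k-1$. By (9), some $\partial_{i_1}\cdots\partial_{i_j}\partial_iv$ is a nonzero element of $F$. Its weight is trivial, so

$$\psi=\chi_{i_1}\cdots\chi_{i_j}\chi_i.$$

By (8), this monomial in the $\partial$'s has exactly $k$ factors. The factors commute, and any $k-2$ of them carry $v$ into $V_2$. By Step 2, all the indices equal $i$.

**Step 4: neighbouring indices.** Suppose that $\partial_lv$ and $\partial_{l+1}v$ are both nonzero for some $l$. Then $\chi_l^{p-1}=\chi_{l+1}^{p-1}$ by Step 3. Since $\chi_{l+1}=\chi_l^p$, we get

$$\chi_l\,\chi_{l+1}^{p-2}=\chi_l^{1-p}\chi_{l+1}^{p-1}=1,$$

contrary to (8). This argument includes the case $e=1$, where $l+1=l$.

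Since $D^kv\ne0$, we can fix $i$ with $\partial_iv\ne0$. Then $\psi=\chi_i^{p-1}$ and $\partial_{i+1}v=\partial_{i-1}v=0$. Put

$$t=\partial_{i+1}+\partial_{i-1},\qquad \zeta=a_{i+1}b_i^{\,p-2}\in H^{2p-3}(P,K).$$

We have $tv=0$ and $\iota(t)=-t$. Each of $a_{i+1}(t)$ and $a_{i-1}(t)$ is $1$ or $2$, and hence is nonzero. The class $\zeta$ has weight $\chi_i^{-p-(p-2)}=\psi^{-2}$. So

$$\zeta x^2\in H^{2p-3}(P,R_2)^T.$$

It remains to show that this class is nonzero.

**Step 5: the pullback of $\zeta$.** Let $\Lambda=K[\theta]/(\theta^p)$. Since $t^p=0$, there is an algebra map $\Lambda\to KP$ with $\theta\mapsto t$. The algebra $\operatorname{Ext}^*_\Lambda(K,K)$ is the tensor product of an exterior algebra on a class $\mathsf a$ of degree $1$ and a polynomial algebra on a class $\mathsf b$ of degree $2$.

Let $(u_l)$ be an $\mathbb F_p$-basis of $P$ with dual basis $(\epsilon_l)$, and write $t\equiv\sum_l\nu_l(u_l-1)\pmod{J^2}$. With standard normalizations, pullback to $\Lambda$ sends

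$$\epsilon_l\mapsto\nu_l\mathsf a,\qquad\beta\epsilon_l\mapsto\nu_l^p\,\mathsf b.$$

To check this, note that both classes are inflated from $K[P/\ker\epsilon_l]$. In that algebra $t$ maps to $(u_l-1)\phi$, where $\phi$ has augmentation $\nu_l$. The comparison map between the standard periodic resolutions is given by $1,\phi,\phi^p$ in degrees $0,1,2$, and the formulas follow.

Since $a_j=\sum_l\alpha(u_l)^{p^j}\epsilon_l$, we obtain

$$a_j\mapsto a_j(t)\,\mathsf a,\qquad b_j\mapsto a_{j-1}(t)^p\,\mathsf b.$$

Hence $\zeta$ pulls back to a nonzero multiple of $\mathsf a\mathsf b^{p-2}$.

**Step 6: nonvanishing.** The $P$-map $R_2\to M\otimes M$ given by $yy'\mapsto y\otimes y'+y'\otimes y$ sends $x^2$ to $2\,x\otimes x$. So it suffices to show that $\zeta\cdot(x\otimes x)$ is nonzero in

$$H^{2p-3}(P,M\otimes M)=\operatorname{Ext}^{2p-3}_{KP}(V,M).$$

This class is obtained from $\zeta\in\operatorname{Ext}^{2p-3}_{KP}(K,K)$ by composing with the two $KP$-linear maps

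$$x\colon V\to K\qquad\text{and}\qquad K\to M,\ \ 1\mapsto x.$$

Both maps split over $\Lambda$. The first has the section $1\mapsto v$, because $tv=0$. The second has the retraction $y\mapsto y(v)$, because $(ty)(v)=y(\iota(t)v)=0$.

So the pullback of our class to $\operatorname{Ext}^{2p-3}_\Lambda(V,M)$ is nonzero, by Step 5. Lemma 4.1(2) gives $H^{2p-3}(\Gamma,R_2)\ne0$, contradicting $\rho>2p-3$. ∎

## 6. Proofs of Theorems B and C, and sharpness

*Proof of Theorem B.* By Lemma 3.1, $\operatorname{depth}S\le\dim F+\rho+1$. Proposition 5.2 gives the bound $\dim F+2k+1$. For odd $p$, Proposition 5.4 gives the bound $\dim F+2p-2$.

Suppose that $k=1$, as is always the case when $p=2$. If $\gamma\le2$, then $\operatorname{depth}S\le n\le\dim F+2$. If $\gamma\ge3$, then $\rho=1$ by Proposition 5.3, which gives the same bound. Choosing $g$ with $\gamma=c$ proves (2).

Finally, suppose that $\gamma=c\ge2p-1$. Propositions 5.3 and 5.4 give $1\le\rho\le2p-3$. By Lemma 3.1, $H^{n-i}_{\mathfrak n}(S)\ne0$ for $i=c-\rho-1$. This $i$ lies in the stated range, and Theorem A identifies the module with $H_i(G,E)$. ∎

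*Proof of Theorem C.* We may assume $m\ge3$. Choose $g$ as in Theorem B, and let $k_j+1$ be the size of its largest Jordan block on $W_j$. Faithfulness gives $k_j\ge1$. Order the summands so that $k_1\le\dots\le k_m$. Then

$$\gamma=\operatorname{rank}(g-1)\ge k_1+\dots+k_m,$$

and Lemma 3.1 gives $n-\operatorname{depth}S\ge\gamma-\rho-1$.

If $k_m=1$, then $\rho=1$ by Proposition 5.3. Hence $\gamma-\rho-1\ge m-2$.

If $k_m\ge2$, then Proposition 5.2 applied to $W_1$ gives $\rho\le2k_1\le k_1+k_2$. Hence

$$\gamma-\rho-1\ \ge\ k_3+\dots+k_m-1\ \ge\ m-2. \qquad ∎$$

**Sharpness of Theorem C.** Let the cyclic group of order $p$ act on $m\ge2$ copies of its two-dimensional indecomposable module. The invariant ring has dimension $2m$, and it has depth $m+2$ by [ES].

**Sharpness of (2).** Let $G$ be the symmetric group on $p$ letters, acting on $m\ge2$ copies of its permutation module. Then $n=mp$ and $c=m(p-1)$. The depth in this case is known from [K3]; we recover it from Theorem A.

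The module $E$ is the permutation module on inverse monomials, twisted by $\mathrm{sgn}^m$. The stabilizer of a monomial is a Young subgroup, so it is either $G$ or of order prime to $p$. For $i\ge1$, the module $H_i(G,E)$ is therefore a direct sum of copies of $H_i(G,\mathrm{sgn}^m)$.

The normalizer of a Sylow subgroup is $C_p\rtimes\mathbb F_p^\times$, and $\mathbb F_p^\times$ acts on $H_{2j-1}(C_p,K)$ and $H_{2j}(C_p,K)$ by the $j$th power character. For odd $p$, the sign restricts to the power $(p-1)/2$. So $H_i(G,\mathrm{sgn}^m)$ vanishes for $i\ge1$ unless $i\equiv c$ or $c-1\pmod{2p-2}$. For $p=2$ this statement is vacuous.

By Theorem A, $H^{n-i}_{\mathfrak n}(S)=0$ for $c-2p+2<i\le c-2$. By (1), it also vanishes for $i>c-2$. Thus equality holds in (2), for every $p$ and for arbitrarily large $c$. When $m=2$, the ring $S$ is Cohen–Macaulay and $c=2p-2$.
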